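# Macdonald plane partitions, KP τ-functions and the Airy edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foda and Wheeler showed that the generating function of Hall–Littlewood plane partitions on a square base is an evaluation of a KP τ-function, that is, a free-fermion quantity. We extend this connection from the total sum to constrained sums, such as the sum over a box, and from Hall–Littlewood to Macdonald weights. With a soft ceiling the sum is still a τ-function. With hard constraints it obeys an exact Fock-space variational formula, which gives a stochastic comparison with free fermions. Our main theorem is that the comparison becomes an equality at the edge: for all fixed $q,t\in(-1,1)$, the extreme rows of Macdonald measures converge jointly to the Airy point process. This gives joint Airy limits for Vuletić's plane partitions and for the $(q,t)$-Plancherel measure.

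## 1. Introduction

### 1.1 The model

Fix $q,t\in(-1,1)$ and put
$$\kappa_n=\kappa_n(q,t)=\frac{1-t^n}{1-q^n}>0 .$$
Let $P_\lambda$ and $Q_\lambda=b_\lambda P_\lambda$ be the Macdonald functions, and let $p_n$ be the power sums. For a plane partition $\pi$ with diagonal slices $\pi^k$ ($k\in\mathbb Z$), Vuletić's weight [V] is
$$F_\pi=b_{\pi^0}\prod_{k\ge0}P_{\pi^k/\pi^{k+1}}(1)\,P_{\pi^{-k}/\pi^{-k-1}}(1)>0 .$$
At $q=0$ this is the weight $A_\pi(t)$ of [FW]. By the branching rule, the sum over plane partitions on an $s\times s$ base with main diagonal $\lambda$ is
$$\sum_{\pi:\ \pi^0=\lambda}F_\pi\,a^{2|\pi^0|}z^{|\pi|}=P_\lambda(u)Q_\lambda(u),\qquad u_i=az^{i-1/2}\quad(1\le i\le s).\tag{1}$$
Pure volume weighting is $a=1$. The row $\lambda_i$ is the $i$-th height on the diagonal. The column $\lambda'_j$ is the position at which the $j$-th level line crosses the diagonal.

More generally, let $X=(X_n)_{n\ge1}$ be real with $\sum X_n^2/n<\infty$. Define a specialization $u$ by $X_n=\kappa_np_n(u)$, and consider the probability measure
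$$M^X_{q,t}(\lambda)=P_\lambda(u)Q_\lambda(u)\exp\Big(-\sum_n\frac{X_n^2}{n\kappa_n}\Big).$$
At $q=t$ it is the Schur measure $M^X(\lambda)\propto s_\lambda(X)^2$, where $s_\lambda(X)$ means $s_\lambda$ evaluated at $p_n=X_n$.

### 1.2 Previous results

*Exact results.* Vuletić [V] found the product formula for the total sum. For $q=0$, Foda and Wheeler [FW] derived it in Fock space and showed that the sum over an $s\times s$ base is an evaluation of a KP τ-function. Unweighted boxed sums are τ-functions [Z]. Refined Cauchy sums with determinantal values appear in [W, BW].

*Edge limits.*

- For $q=t$, Airy asymptotics are classical [BDJ, BOO, J, O2, FS]. They are also known in the Pfaffian case $(q,t)=(0,-1)$ [Mat].
- For $q=0$, Dimitrov [D] proved Tracy–Widom fluctuations for the first level line of Vuletić's plane partitions, away from the main diagonal. He conjectured that all the level lines converge to the Airy line ensemble.
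- Aggarwal, Corwin and Hegde [ACH] proved Airy line ensemble convergence for the columns of a homogeneous Hall–Littlewood process.
- For general $q,t\in[0,1)$, Borodin [B] proved that the *first* column of a Macdonald measure is asymptotically equivalent to that of a Schur measure. Gorin [G] proved the law of large numbers for the rows and columns of Macdonald coherent measures.
- Airy$_\beta$ limits are known for different models: Jack processes [X], and certain β-dynamics, including a principally specialized Macdonald process [HXX].

I know of no earlier edge limit for the second row or column when $q\ne t$ are fixed and both nonzero. The same holds for the second row when $q=0$ and $0<|t|<1$.

### 1.3 Results

**Theorem A (τ-functions with a soft ceiling).** Let $X_n=\kappa_np_n(u)$ and $Y_n=\kappa_np_n(v)$. The formal identity
$$\sum_\lambda r_\lambda P_\lambda(u)Q_\lambda(v)=\exp\Big(\sum_n(\kappa_n^{-1}-1)\frac{X_nY_n}{n}\Big)\sum_\lambda\ \prod_{(i,j)\in\lambda}\varrho(j-i)\ s_\lambda(X)s_\lambda(Y)$$
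holds in the following two cases.

1. $q\neq0$, $\zeta$ is generic, $\displaystyle r_\lambda=\prod_{j\le\lambda_1}\frac{1+\zeta q^{-j}t^{\lambda'_j}}{1+\zeta q^{-j}}$ and $\displaystyle\varrho(k)=\frac{1+\zeta q^{-k}}{1+\zeta q^{-k-1}}$.
2. $q=0$, $c\in\mathbb Z_{\ge0}$, $r_\lambda=t^{\sum_i\max(\lambda_i-c,0)}$ and $\varrho(k)=\mathbf 1_{k<c}$.

In both cases the sum is a KP τ-function in the times $X_n/n$, and also in the times $Y_n/n$.

Letting $c\to\infty$ in case 2 recovers the product formula and the τ-function property in [FW]. Theorem A is a short consequence of a known independence property of Macdonald's operators [Mac, W, B], and I include it as a tool. **The new results are Theorems B and C and the two corollaries.**

Call a set $D$ of partitions a *lower set* if $\lambda\in D$ and $\nu_1+\dots+\nu_k\le\lambda_1+\dots+\lambda_k$ for all $k$ imply $\nu\in D$. For example, with $D=\{\lambda_1\le c\}$ in (1), $M^X_{q,t}(D)$ is the generating function of the $s\times s\times c$ box divided by that of the $s\times s$ base.

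Let $V_D=\operatorname{span}\{s_\lambda:\lambda\in D\}$. Put $x_n=p_n/\sqrt n$. For any positive sequence $\kappa$ define, in multi-index notation,
$$\Big\|\sum_\alpha f_\alpha x^\alpha\Big\|_\kappa^2=\sum_\alpha|f_\alpha|^2\,\alpha!\,\kappa^{-\alpha}.$$

**Theorem B (hard constraints).** For every lower set $D$,
$$1-M^X_{q,t}(D)=\inf_{f\in V_D}\big\|1-f\,e^{-\sum_nX_np_n/n}\big\|^2_{\kappa(q,t)} .$$
Hence $M^X_{q,t}(D)\le M^X_{q',t'}(D)$ whenever $\kappa_n(q,t)\le\kappa_n(q',t')$ for all $n$. In particular, $M^X_{q,t}(D)\le M^X(D)$ if $0\le q\le t$, and the reverse inequality holds if $0\le t\le q$.

Now let $X$ depend on a parameter $N\to\infty$. Define $J_m$ by
$$\sum_{m\in\mathbb Z}J_me^{im\varphi}=\exp\Big(2i\sum_n\frac{X_n}{n}\sin n\varphi\Big).$$
We say that $X$ has an *Airy edge at $(\mu,\sigma)=(\mu_N,\sigma_N)$* if $\sigma\to\infty$, $\mu/\sigma\to\infty$ and, with $y_m=(m-\mu)/\sigma$,
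$$\sigma J_m-\operatorname{Ai}(y_m)\to0\ \text{ uniformly for bounded }y_m,\qquad|\sigma J_m|\le Ce^{-y_m}\ \text{ for all }m.\tag{2}$$
This condition does not involve $q$ or $t$. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy point process.

**Theorem C (main theorem).** Suppose $X$ has an Airy edge at $(\mu,\sigma)$, and let $\lambda$ have law $M^X_{q,t}$. Then for every $r$,
$$\Big(\frac{\lambda_1-\mu}{\sigma},\dots,\frac{\lambda_r-\mu}{\sigma}\Big)\Longrightarrow(\mathfrak a_1,\dots,\mathfrak a_r).$$

Below, convergence of sequences means convergence of finite-dimensional distributions.

**Corollary 1 (plane partitions).** Fix $\delta>0$. Let $z=e^{-1/N}$, $\delta N\le s\le\infty$ and $\delta\le a\le1$. Sample $\pi$ with the weights in (1), and let $\lambda=\pi^0$.

(a) *Level lines.* We have $((\lambda'_j-\mu)/\sigma)_j\Rightarrow(\mathfrak a_j)_j$, where
$$\mu=2\sum_i\frac{u_i}{1+u_i},\qquad\sigma^3=\sum_i\frac{u_i(1-u_i)}{(1+u_i)^3}.$$

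(b) *Other slices.* Let $s=\infty$, $a=1$, $k=O(N)$ and $b=z^{|k|/2}$. Then
$$\left(\frac{(\pi^k)'_j-2N\log(1+b)}{\big(Nb/(1+b)^2\big)^{1/3}}\right)_j\Longrightarrow(\mathfrak a_j)_j .$$

(c) *Heights.* If $a\le1-\delta$, then $((\lambda_i-\mu)/\sigma)_i\Rightarrow(\mathfrak a_i)_i$, where $\mu=2\sum_n\kappa_np_n(u)$ and $\sigma^3=\sum_nn^2\kappa_np_n(u)$. In particular, the generating function of the $s\times s\times\lfloor\mu+\sigma y\rfloor$ box, divided by that of the $s\times s$ base, tends to the Tracy–Widom distribution $F_2(y)$.

At $q=0$, part (b) proves the fixed-slice form of Dimitrov's conjecture, including on the main diagonal.

Write $p_1^n=\sum_\lambda\dim_{q,t}(\lambda)P_\lambda$. The *$(q,t)$-Plancherel measure* on partitions of $n$ is $\dim_{q,t}(\lambda)P_\lambda(\mathrm{Pl})$, where $\mathrm{Pl}$ sends $p_1$ to $1$ and all other $p_k$ to $0$.

**Corollary 2.** Under this measure, as $n\to\infty$,
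$$\left(\frac{\lambda_i-2\sqrt{\kappa_1n}}{(\kappa_1n)^{1/6}}\right)_i\Longrightarrow(\mathfrak a_i)_i .$$
The same holds for the columns, with $\kappa_1$ replaced by $1/\kappa_1$.

Theorems B and C concern one slice at a time and require the two specializations to be equal. I do not prove line ensemble convergence, and I do not claim that the hard-constrained sums are exactly τ-functions.

*Method.* In Theorem B only the norm depends on $(q,t)$. We build near-optimal test vectors for the Schur norm whose norms barely depend on $\kappa$. Theorem A supplies one such vector, and smeared fermions generate the others from it.

## 2. Proof of Theorem A

We use the following facts from [Mac, Ch. VI]. They hold throughout $(-1,1)^2$, where the scalar product is positive definite and all coefficients are regular.

**(M1)** $P_\lambda$ equals $s_\lambda$ plus a combination of Schur functions lower in dominance order. The $P_\lambda$ are orthogonal for $\|\cdot\|_\kappa$, with $\|P_\lambda\|_\kappa^2=1/b_\lambda$. Moreover,
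$$H_{q,t}(u,v):=\sum_\lambda P_\lambda(u)Q_\lambda(v)=\exp\sum_n\kappa_np_n(u)p_n(v)/n .$$

**(M2)** Define $u'$ by $p_n(u')=(-1)^{n-1}\kappa_np_n(u)$. Then $P_\lambda(u;q,t)=Q_{\lambda'}(u';t,q)$ and $Q_\lambda(u;q,t)=P_{\lambda'}(u';t,q)$.

**(M3)** Let $T_{q,i}$ replace $u_i$ by $qu_i$. On $P_\lambda(u_1,\dots,u_n)$, the operator
$$\sum_{I\subset\{1,\dots,n\}}\zeta^{|I|}t^{\binom{|I|}2}\prod_{i\in I,\,j\notin I}\frac{tu_i-u_j}{u_i-u_j}\prod_{i\in I}T_{q,i}$$
has eigenvalue $\prod_{i\le n}(1+\zeta q^{\lambda_i}t^{n-i})$.

Apply (M3) to $H_{q,t}$. The ratio $T_{q,i}H_{q,t}/H_{q,t}=\prod_k(1-u_iv_k)/(1-tu_iv_k)$ does not depend on $q$. Replace $\zeta$ by $\zeta t^{-n}$, divide by $\prod_{i\le n}(1+\zeta t^{-i})$, and interchange the names $q$ and $t$. We find that
$$\frac1{H_{t,q}(u',v')}\sum_\nu\prod_{j\le\ell(\nu)}\frac{1+\zeta q^{-j}t^{\nu_j}}{1+\zeta q^{-j}}\,P_\nu(u';t,q)\,Q_\nu(v';t,q)$$
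is independent of $t$, for fixed alphabets $u',v'$. The coefficients do not involve $n$, so this is an identity of symmetric functions.

Equate this expression with its value at $t=q$, and then choose $u',v'$ as in (M2). We have $H_{t,q}(u',v')=H_{q,t}(u,v)$ and $s_{\lambda'}(u')=s_\lambda(X)$. Also, by telescoping,
$$\prod_{i\le\lambda'_j}\varrho(j-i)=\frac{1+\zeta q^{\lambda'_j-j}}{1+\zeta q^{-j}}.$$
This proves case 1.

For case 2, put $\zeta=q^{c+1/2}$ and let $q\downarrow0$ in each degree. On both sides, the factor of a column $j\le c$ tends to $1$. The factor of a nonempty column $j>c$ tends to $t^{\lambda'_j}$ on the left and to $0$ on the right.

Finally, every series $\sum_\lambda\prod_{(i,j)\in\lambda}\varrho(j-i)\,s_\lambda(X)s_\lambda(Y)$ is a KP τ-function in each set of times [OS]. Multiplying by the exponential of a linear form in the times preserves this property. ∎

For real $Y=X$ with $\sum X_n^2/n<\infty$, all series in case 2 converge absolutely. Therefore
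$$\sum_\lambda t^{\sum_i\max(\lambda_i-c,0)}\,M^X_{0,t}(\lambda)=M^X(\lambda_1\le c).\tag{3}$$

## 3. The variational formula

Let $\mathcal F_\kappa$ be the completion of $\mathbb C[x_1,x_2,\dots]$ in the norm $\|\cdot\|_\kappa$. This is a Bargmann–Fock space of functions on $\ell^2$. For real $\eta\in\ell^2$, the exponentials $e_\eta=\exp\sum_n\eta_nx_n$ span a dense subspace, and
$$\langle e_\eta,e_{\eta'}\rangle_\kappa=\exp\sum_n\eta_n\eta'_n/\kappa_n .$$
Put $\xi_n=X_n/\sqrt n$. Checking on exponentials shows that the Weyl operator
$$(U_\kappa f)(x)=f(x+\xi/\kappa)\,e_{-\xi}(x)\exp\Big(-\tfrac12\sum_n\xi_n^2/\kappa_n\Big)$$
is unitary on $\mathcal F_\kappa$ and sends $e_\xi/\|e_\xi\|_\kappa$ to $1$.

**Proof of Theorem B.** By (M1), $e_\xi=\sum_\lambda Q_\lambda(u)P_\lambda$ is an orthogonal expansion, and its terms have squared norms $P_\lambda(u)Q_\lambda(u)$. By triangularity, $V_D=\operatorname{span}\{P_\lambda:\lambda\in D\}$. So $1-M^X_{q,t}(D)$ is the squared distance in $\mathcal F_\kappa$ from $e_\xi/\|e_\xi\|_\kappa$ to $V_D$.

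By the Murnaghan–Nakayama rule, $\partial_n=\partial/\partial x_n$ maps $s_\lambda$ to a combination of $s_\nu$ with $\nu\subset\lambda$. Thus $V_D$ is stable under every $\partial_n$, and hence under translations. It follows that
$$U_\kappa V_D=e_{-\xi}V_D=:W_D$$
for every $\kappa$. Applying $U_\kappa$ gives the formula. The inequalities follow because $\|\cdot\|_\kappa$ decreases as $\kappa$ increases. ∎

From now on, $\mathcal F$, $\|\cdot\|$ and $U$ without a subscript refer to $\kappa\equiv1$, for which the $s_\lambda$ are orthonormal. Put
$$\Omega=e_\xi/\|e_\xi\|,\qquad\nabla_n=\partial_n-\xi_n .$$
Then $\nabla_n\Omega=0$ and $U\nabla_n=\partial_nU$. Let $\mathcal D$ be the space of vectors all of whose partial derivatives lie in $\mathcal F$. It contains $\Omega$ and all polynomials.

A *weight* is a sequence $w$ with $0\le w_n\le C\rho^n$ for some $C$ and some $\rho<1$. For $\Phi\in\mathcal D$ define
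$$\mathcal E_w(\Phi)=\sum_{\alpha\ne0}\frac{w^\alpha}{\alpha!}\|\nabla^\alpha\Phi\|^2 .$$
The binomial theorem gives $\sum_\alpha w^\alpha\|\partial^\alpha f\|^2/\alpha!=\|f\|^2_{1/(1+w)}$. Taking $f=U(\Omega-\Phi)$, we obtain
$$\|1-U\Phi\|^2_{1/(1+w)}=\|\Omega-\Phi\|^2+\mathcal E_w(\Phi).\tag{4}$$

**Lemma 1.** Let $D$ be a lower set, and let $w$ be the weight $w_n=\max(\kappa_n,\kappa_n^{-1})-1$.

(a) If $\Phi\in V_D$, then $1-M^X_{q,t}(D)\le\|\Omega-\Phi\|^2+\mathcal E_w(\Phi)$.

(b) If $\Phi\in\mathcal D$ is orthogonal to $V_D$ in $\mathcal F$, then $M^X_{q,t}(D)\le\|\Omega-\Phi\|^2+\mathcal E_w(\Phi)$.

*Proof.* Both $\|\cdot\|_\kappa$ and $\|\cdot\|_{1/\kappa}$ are at most $\|\cdot\|_{1/(1+w)}$. Part (a) follows from Theorem B and (4), since $U\Phi\in W_D$.

For (b), every $f\in W_D$ is orthogonal to $U\Phi$ in $\mathcal F$. Hence
$$|\langle f,1\rangle_\kappa|=|f(0)|=|\langle f,1-U\Phi\rangle|\le\|f\|_\kappa\,\|1-U\Phi\|_{1/\kappa}.$$
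By Theorem B, $M^X_{q,t}(D)=\sup_{0\ne f\in W_D}|\langle f,1\rangle_\kappa|^2/\|f\|_\kappa^2$. Now use (4). ∎

Let $V_c=\operatorname{span}\{s_\lambda:\lambda_1\le c\}$, and let $\Pi_c$ be the orthogonal projection of $\mathcal F$ onto its closure. The next lemma is where the τ-function identity enters.

**Lemma 2.** For each weight $w$ there is $\theta\in(0,1)$ such that, for all $X$ and all integers $0\le k\le c$,
$$\inf_{\Phi\in V_c}\big(\|\Pi_c\Omega-\Phi\|^2+\mathcal E_w(\Phi)\big)\le M^X(c-k<\lambda_1\le c)+\theta^{k+1}.$$

*Proof.* For $\theta$ close to $1$ we have $w_n\le\theta^n/(1-\theta^n)$ for all $n$. Since $\mathcal E_w$ increases with $w$, we may assume equality. Then $1/(1+w)=\kappa(0,\theta)$.

For $\Phi\in V_c$ we have $\|\Omega-\Phi\|^2=1-M^X(\lambda_1\le c)+\|\Pi_c\Omega-\Phi\|^2$. By Theorem B and (4), the infimum therefore equals
$$M^X(\lambda_1\le c)-M^X_{0,\theta}(\lambda_1\le c).$$
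Identity (3), with ceiling $c-k$, gives $M^X(\lambda_1\le c-k)\le M^X_{0,\theta}(\lambda_1\le c)+\theta^{k+1}$. ∎

## 4. Free fermions

### 4.1 Standard facts

Identify $\mathcal F$ with the charge-zero part of fermionic Fock space, so that $s_\lambda$ has particles at the sites $\lambda_i-i$; see [O1]. Let $\psi_m$ create a particle at $m\in\mathbb Z$.

For real, finitely supported $f$, put $\psi(f)=\sum_mf(m)\psi_m$. Its operator norm is $\|f\|_{\ell^2}$. We have $\sqrt n\,\partial_n=\sum_m\psi_{m-n}\psi_m^*$. If $S$ is the right shift on $\ell^2(\mathbb Z)$, this gives
$$\sqrt n\,[\partial_n,\psi(f)\psi(g)^*]=\psi(S^{-n}f)\psi(g)^*-\psi(f)\psi(S^ng)^*.\tag{5}$$
The bilinear $\psi(f)\psi(g)^*$ preserves polynomials. By (5), it also preserves $\mathcal D$.

By [O1], the particles under $M^X$ form a determinantal process with kernel $K$, and
$$K(m,m')=\sum_{k\ge1}J_{m+k}J_{m'+k},\qquad\|\psi(f)^*\Omega\|^2=\langle Kf,f\rangle .$$
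In particular, $0\le K\le1$.

The Airy kernel $\mathcal K(y,y')=\int_0^\infty\operatorname{Ai}(y+v)\operatorname{Ai}(y'+v)\,dv$ defines an orthogonal projection on $L^2(\mathbb R)$. If $\chi=\mathbf 1_{[-L,\infty)}$, then $\chi\mathcal K\chi$ is trace class and $\det(1-\chi\mathcal K\chi)=F_2(-L)>0$ [TW]. Thus $1-\chi\mathcal K\chi$ is invertible.

Assume from now on that $X$ has an Airy edge. By (2) and Riemann summation,
$$\sigma K(m,m')-\mathcal K(y_m,y_{m'})\to0\ \text{ locally uniformly},\qquad\sigma K(m,m)\le C'e^{-2y_m}.\tag{6}$$
By Hadamard's inequality and dominated convergence, the joint factorial moments of the particle counts in rescaled intervals bounded below converge to those of the Airy process. This is the known case $q=t$ of Theorem C [BOO, J].

For finitely supported $f_N\in\ell^2(\mathbb Z)$, write $f_N\to f$ if the step functions $y\mapsto\sqrt\sigma\,f_N(\lfloor\mu+\sigma y\rfloor)$ converge to $f$ in $L^2(\mathbb R)$. In that case
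$$\|S^nf_N-f_N\|\to0\ \text{ for each }n\in\mathbb Z,\qquad\|\psi(f_N)^*\Omega\|^2\to\langle\mathcal Kf,f\rangle.\tag{7}$$
The first claim is continuity of translation in $L^2$. The second follows from (6) for discretizations of continuous, compactly supported $f$. It extends to the general case by density, since $0\le K,\mathcal K\le1$.

### 4.2 Flat sequences

Call a sequence $\Phi_N\in\mathcal D$ *$w$-flat* if $\|\Phi_N\|$ is bounded and $\mathcal E_w(\Phi_N)\to0$. These sequences form a vector space. The sequence $\Omega$ is $w$-flat for every $w$.

**Lemma 3.** Let $f_N\to f$ and $g_N\to g$, and put $B=\psi(f_N)\psi(g_N)^*$. If $\Phi_N$ is $2w$-flat, then $B\Phi_N$ is $w$-flat.

*Proof.* Let $B_\beta$ be the iterated commutator of $B$ in which $[\partial_n,\cdot\,]$ is applied $\beta_n$ times. By (5), $B_\beta$ is $\prod_nn^{-\beta_n/2}$ times a sum of $2^{|\beta|}$ terms of the form $\pm\psi(S^{-i}f_N)\psi(S^jg_N)^*$. Hence $\|B_\beta\|\le C2^{|\beta|}$.

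If $\beta\neq0$, half of these terms carry each sign, so $\|B_\beta\|\to0$ by (7). Since $\sum_\beta(8w)^\beta/\beta!<\infty$, dominated convergence gives
$$\epsilon_N:=\sum_{\beta\ne0}\frac{(2w)^\beta}{\beta!}\|B_\beta\|^2\to0 .$$
By the Leibniz rule and Cauchy–Schwarz,
$$\|\nabla^\alpha B\Phi_N\|^2\le2^{|\alpha|}\sum_{\beta+\gamma=\alpha}\frac{\alpha!}{\beta!\,\gamma!}\|B_\beta\|^2\,\|\nabla^\gamma\Phi_N\|^2 .$$
Multiplying by $w^\alpha/\alpha!$ and summing over $\alpha\ne0$, we get
$$\mathcal E_w(B\Phi_N)\le\|B\|^2\mathcal E_{2w}(\Phi_N)+\epsilon_N\big(\|\Phi_N\|^2+\mathcal E_{2w}(\Phi_N)\big)\to0 .\qquad∎$$

## 5. Proof of Theorem C

For $\eta\in\mathbb R^r$, consider the lower set
$$D(\eta)=\{\lambda:\ \lambda_1+\dots+\lambda_k\le k\mu+\sigma\eta_k\ \text{ for all }k\le r\}.$$
Let $F(\eta)$ be the probability that $\mathfrak a_1+\dots+\mathfrak a_k\le\eta_k$ for all $k\le r$. This function is continuous, because $(\mathfrak a_1,\dots,\mathfrak a_r)$ has a density. We know that $M^X(D(\eta))\to F(\eta)$.

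Partial sums determine the rows, so it suffices to prove that $M^X_{q,t}(D(\eta))\to F(\eta)$. Fix $\eta$ and $\varepsilon>0$, and let $w$ be the weight of Lemma 1. We write $\eta\pm2\varepsilon$ for the coordinatewise shifts.

### Step 1. Coarse-graining the edge

Divide $[-L,L)$ into $d$ intervals $[l_j,l_j+h)$ of length $h=2L/d$. Put $c=\lceil\mu-\sigma L\rceil$, and let $I_j$ be the block of sites $m$ with $y_m\in[l_j,l_j+h)$.

Let $f_j$ be the indicator of $I_j$, normalized in $\ell^2$. Then $f_j\to\hat f_j:=h^{-1/2}\mathbf 1_{[l_j,l_j+h)}$. Consider the following operators:

- $n_j=\psi(f_j)\psi(f_j)^*$;
- $\mathcal N_j$, the number of particles in $I_j$;
- $\mathcal N$, the number of particles at sites $\ge c$;
- $R=\mathcal N-\sum_jn_j$.

Complete each $f_j$ to an orthonormal basis of $\ell^2(I_j)$, and use the site basis beyond the last block. All the operators above are sums of occupation numbers in this basis. They therefore commute, and the state $\Omega$ gives them a joint law $\mathbf P$.

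Under $\mathbf P$ we have $n_j\in\{0,1\}$, $n_j\le\mathcal N_j$ and $R\in\mathbb Z_{\ge0}$. The counts $(\mathcal N_1,\dots,\mathcal N_d,\mathcal N)$ have the same law as under $M^X$. By (6) and (7),
$$\lim_{N\to\infty}\mathbf ER=\int_{-L}^\infty\mathcal K(y,y)\,dy-\sum_j\langle\mathcal K\hat f_j,\hat f_j\rangle .$$
As $d\to\infty$, the right side tends to $\int_L^\infty\mathcal K(y,y)\,dy$. Also, the Airy process has infinitely many points. So we can fix first $L$ and then $d$ such that $rh<\varepsilon/2$ and, for all large $N$,
$$\mathbf P(R\ne0)\le\varepsilon,\qquad\mathbf P(\mathcal N<r)\le\varepsilon.\tag{8}$$

For $T\subset\{1,\dots,d\}$ with $|T|\ge r$, let $\Sigma_k(T)$ be the sum of the $k$ largest $l_j$ with $j\in T$. Call such a $T$ *inside* if $\Sigma_k(T)\le\eta_k-\varepsilon$ for all $k\le r$. Call it *outside* if $\Sigma_k(T)>\eta_k+\varepsilon$ for some $k\le r$. For large $N$, the following hold.

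(i) Suppose $\lambda$ has exactly one particle in each $I_j$, $j\in T$, and no other particle at a site $\ge c$. Then for $k\le r$,
$$\big|(\lambda_1+\dots+\lambda_k-k\mu)/\sigma-\Sigma_k(T)\big|\le rh+r^2/\sigma\le\varepsilon .$$
In particular, $\lambda\in D(\eta)$ if $T$ is inside.

(ii) Suppose $\lambda$ has at least one particle in each $I_j$, $j\in T$. Then $\lambda_1+\dots+\lambda_k\ge k\mu+\sigma\Sigma_k(T)$ for $k\le r$. In particular, $\lambda\notin D(\eta)$ if $T$ is outside.

Put $\mathbf T=\{j:n_j=1\}$ and $\mathbf T'=\{j:\mathcal N_j=1\}$. When $R=0$, we have $\mathbf T=\mathbf T'$ and $\mathcal N=|\mathbf T'|$. By (8), the event $\{\mathcal N=|\mathbf T'|\ge r\}$ therefore has $M^X$-probability at least $1-2\varepsilon$.

On that event, (i) shows that $\mathbf T'$ is inside if $\lambda\in D(\eta-2\varepsilon)$, and outside if $\lambda\notin D(\eta+2\varepsilon)$. Using (8) once more,
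$$\mathbf P(\mathbf T\text{ inside},\ R=0)\ge F(\eta-2\varepsilon)-3\varepsilon-o(1),\tag{9}$$
$$\mathbf P(\mathbf T\text{ outside})\ge1-F(\eta+2\varepsilon)-3\varepsilon-o(1).\tag{10}$$

### Step 2. The upper bound

Put
$$\Psi=\sum_{T\text{ outside}}\ \prod_{j\in T}n_j\prod_{j\notin T}(1-n_j)\ \Omega .$$
This is the spectral projection of $\Omega$ onto the event that $\mathbf T$ is outside. It is $w$-flat, by repeated use of Lemma 3. It is orthogonal to $V_{D(\eta)}$, by (ii) and $n_j\le\mathcal N_j$. Lemma 1(b) and (10) give
$$M^X_{q,t}(D(\eta))\le1-\mathbf P(\mathbf T\text{ outside})+o(1)\le F(\eta+2\varepsilon)+3\varepsilon+o(1).\tag{11}$$

### Step 3. The lower bound

We need a flat vector that lies exactly in $V_{D(\eta)}$. We start from a flat vector with no particles at sites $\ge c$, and then move particles up into the blocks.

Apply Lemma 2 with the weight $2^dw$ and $k=\lfloor\sqrt\sigma\rfloor$. By (6),
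$$M^X(c-k<\lambda_1\le c)\le\sum_{c-k\le m<c}K(m,m)\to0 .$$
So there is a $2^dw$-flat sequence $\Phi\in V_c$ with $\|\Phi-\Pi_c\Omega\|\to0$.

With $\chi=\mathbf 1_{[-L,\infty)}$, define
$$\phi_j=(1-\chi\mathcal K\chi)^{-1}\hat f_j,\qquad\hat g_j=(1-\chi)\mathcal K\phi_j .$$
Then $\phi_j=\chi\phi_j$. Since $\mathcal K^2=\mathcal K$,
$$\mathcal K\hat g_j=\mathcal K(\phi_j-\chi\mathcal K\chi\phi_j)=\mathcal K\hat f_j .$$
The function $\hat g_j$ is supported in $(-\infty,-L)$. We can therefore choose $g_j\to\hat g_j$ supported on finitely many sites $m<c$. By (7),
$$\|\psi(f_j-g_j)^*\Omega\|\to0.\tag{12}$$

Now put
$$\Psi'=\sum_{T\text{ inside}}\ \prod_{j\in T}\big(\psi(f_j)\psi(g_j)^*\big)\ \Phi .$$
This is a polynomial, and it is $w$-flat by Lemma 3. Every configuration occurring in the term $T$ has exactly one particle in each $I_j$, $j\in T$, and no other particle at a site $\ge c$. Hence $\Psi'\in V_{D(\eta)}$ by (i).

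It remains to identify $\Psi'$ up to $o(1)$. Let $\psi(f_T)=\prod_{j\in T}\psi(f_j)$, with the factors in increasing order, and define $\psi(g_T)$ in the same way. The $f$'s and the $g$'s have disjoint supports, so the term $T$ equals $\psi(f_T)\psi(g_T)^*\Phi$.

Extend $\Pi_c$ to all charges as the projection onto states with no particle at sites $\ge c$. It commutes with each $\psi(g_j)^*$. Annihilation operators anticommute, so (12) and a telescoping sum give $\psi(g_T)^*\Omega=\psi(f_T)^*\Omega+o(1)$. Therefore, in norm,
$$\psi(f_T)\psi(g_T)^*\Phi=\psi(f_T)\,\Pi_c\,\psi(f_T)^*\Omega+o(1).$$

The operator $\psi(f_T)\Pi_c\psi(f_T)^*$ is the spectral projection onto the event $\{\mathbf T=T,\ R=0\}$. Thus
$$\|\Omega-\Psi'\|^2=1-\mathbf P(\mathbf T\text{ inside},\ R=0)+o(1).$$
Lemma 1(a) and (9) give
$$M^X_{q,t}(D(\eta))\ge F(\eta-2\varepsilon)-3\varepsilon-o(1).\tag{13}$$

Letting $N\to\infty$ and then $\varepsilon\to0$ in (11) and (13) completes the proof. ∎

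## 6. Proofs of the corollaries

The next lemma is a standard saddle-point computation. The constants $C,\delta,\delta'>0$ and $\rho<1$ do not depend on $N$.

**Lemma 4.** $X$ has an Airy edge in each of the following cases.

(R) $0\le X_n\le CN\rho^n$ and $X_1\ge\delta N$. Here $\mu=2\sum X_n$ and $\sigma^3=\sum n^2X_n$.

(C) $X_n=(-1)^{n-1}\sum_iu_i^n$, where $0<u_i<1$, $\sum u_i\le CN$, and at least $\delta N$ of the $u_i$ lie in $[\delta,1-\delta]$. Here $\mu$ and $\sigma$ are as in Corollary 1(a).

*Proof.* Put $G(\omega)=2\sum_nX_n\sinh(n\omega)/n$. In case (C) this continues analytically as
$$G(\omega)=\sum_i\log\frac{1+u_ie^\omega}{1+u_ie^{-\omega}} .$$
In both cases $e^G$ is holomorphic near a fixed strip $0\le\operatorname{Re}\omega\le\delta'$. On a fixed disc about $0$, the function $G$ is odd, holomorphic and $O(N)$. Differentiating gives
$$G(\omega)=\mu\omega+\sigma^3\omega^3/3+O(N|\omega|^5),\qquad\mu\asymp\sigma^3\asymp N.\tag{14}$$

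We claim that for small $\epsilon>0$ and $|\varphi|\le\pi$,
$$|e^{G(\epsilon+i\varphi)}|\le e^{G(\epsilon)-\delta'N\epsilon\varphi^2}.\tag{15}$$
In case (R), this follows from $G(\epsilon)-\operatorname{Re}G(\epsilon+i\varphi)\ge2X_1\sinh\epsilon\,(1-\cos\varphi)$.

In case (C), write $u_i=e^{-\ell}$. The $i$-th factor of $e^G$ has squared modulus
$$e^{2\epsilon}\,\frac{\cosh(\ell-\epsilon)+\cos\varphi}{\cosh(\ell+\epsilon)+\cos\varphi}.$$
This increases with $\cos\varphi$. When $u_i\in[\delta,1-\delta]$, its logarithmic derivative in $\cos\varphi$ is at least a positive constant times $\epsilon$. This proves (15).

Now move the Fourier integral for $J_m$ to the line $\omega=(1+iv)/\sigma$:
$$\sigma J_m=\frac1{2\pi}\int_{-\pi\sigma}^{\pi\sigma}e^{G(\omega)-m\omega}\,dv .$$
By (14) and (15), the integrand is bounded by $C'e^{-y_m-\delta''v^2}$ for some constants $C',\delta''>0$. If $y_m\to y$, it converges pointwise to $\exp\big((1+iv)^3/3-y(1+iv)\big)$. Dominated convergence and the contour integral for $\operatorname{Ai}$ give (2). ∎

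**Proof of Corollary 1.** We have $\sum_iu_i\le N$. The $u_i$ with $\delta N/2\le i\le\delta N$ lie in a fixed compact subset of $(0,1)$.

(c) By (1), $\lambda$ has law $M^X_{q,t}$ with $X_n=\kappa_np_n(u)$. For $a\le1-\delta$ this is case (R), and Theorem C applies.

(a) By (M2), $\lambda'$ has law $M^{X'}_{t,q}$ with $X'_n=(-1)^{n-1}p_n(u)$. This is case (C). Apply Theorem C with parameters $(t,q)$.

(b) By the skew Cauchy identity [Mac, VI.7], the probability that $\pi^k=\lambda$ is proportional to $Q_\lambda(u)P_\lambda(z^{|k|}u)$. By homogeneity, this equals $P_\lambda(bu)Q_\lambda(bu)$. So (a) applies with $a=b$. Comparing the sums with integrals gives $\mu=2N\log(1+b)+O(1)$ and $\sigma^3=Nb/(1+b)^2+O(1)$. ∎

**Proof of Corollary 2.** Let $X=(\gamma,0,0,\dots)$. Since $e^{\gamma p_1}=\sum_\lambda Q_\lambda(u)P_\lambda$, the measure $M^X_{q,t}$ is the mixture of the $(q,t)$-Plancherel measures in which the size is Poisson with mean $\gamma^2/\kappa_1$. Case (R) applies, with $\mu=2\gamma$ and $\sigma=\gamma^{1/3}$.

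We remove the Poisson mixing by the usual monotonicity argument, as in [BDJ]. In the Pieri rule $p_1P_\lambda=\sum_\nu c_{\lambda\nu}P_\nu$, the partition $\nu$ is $\lambda$ with one box added, and $c_{\lambda\nu}>0$. The transition probabilities $c_{\lambda\nu}P_\nu(\mathrm{Pl})/P_\lambda(\mathrm{Pl})$ therefore couple the Plancherel measures into one growing diagram. So the probability of a lower set is nonincreasing in $n$.

Up to $o(1)$, this probability at size $n$ thus lies between its values for the Poisson means $n\pm n^{3/5}$. These choices change $\mu$ by $O(n^{1/10})=o(\sigma)$, and Theorem C gives the statement for rows. By (M2), transposition turns the $(q,t)$-Plancherel measure into the $(t,q)$-Plancherel measure, which gives the statement for columns. ∎
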